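\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=3.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\LL{\mathcal{L}}
\newcommand\UU{\mathcal{U}}
\newcommand\Sph{\mathbb{S}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ent}{ent}

\title{Local rigidity of half-pinched Lyapunov spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the geodesic flow of a closed complex, quaternionic or Cayley
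hyperbolic manifold is characterized among $C^{1+\alpha}$-close smooth flows, up
to smooth orbit equivalence, by the $1/2$-pinching of the Lyapunov exponents on
periodic orbits. This answers a question of Boland and Katok and gives a local,
dynamical counterpart of the $1/4$-pinching theorems of Hern\'andez, Yau--Zheng
and Gromov. The result comes with a H\"older stability estimate. The proof turns
the inequalities on periodic orbits into a pointwise bound for the failure of
conformality on the slow unstable bundle, averages out this failure using the
ergodicity of parallel transport, and compares the outcome with a length--volume
inequality on horospheres.
\end{abstract}

\maketitle

{\footnotesize\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

The sectional curvatures of a negatively curved symmetric space of nonconstant
curvature fill out the interval $[-4,-1]$, and on closed quotients this pinching
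is rigid. Hern\'andez \cite{Her91} and Yau--Zheng \cite{YZ91} proved that a metric
with curvature in $[-4,-1]$ on a closed complex hyperbolic manifold is locally
symmetric, and Gromov \cite{Gro91} treated the quaternionic case. These theorems
are proved with harmonic maps. Curvature pinching also has a purely dynamical
consequence: the positive Lyapunov exponents of the geodesic flow lie in $[1,2]$.
In this paper we show that, near the symmetric space, this much weaker condition
already forces rigidity, even among flows that do not come from any metric.
\medskip

Throughout, $X$ is a closed connected locally symmetric space of nonconstant
negative curvature, normalized as above, and $g^t$ is its geodesic flow on the
unit tangent bundle $SX$, with generator $Z_0$. The positive exponents of $g^t$ are
\[
 (\chi_1,\dots,\chi_d)=(\underbrace{1,\dots,1}_{h},\underbrace{2,\dots,2}_{v}),
 \qquad d=h+v=\dim X-1,\quad v\in\{1,3,7\}.
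\]
A vector field $Z$ near $Z_0$ generates an Anosov flow $f^t$. For a periodic orbit
$\gamma$ of $f^t$, we write $\lambda_1^+(\gamma)\le\dots\le\lambda_d^+(\gamma)$ for
its positive exponents and $\lambda_1^-(\gamma)\le\dots\le\lambda_d^-(\gamma)$ for
the absolute values of its negative ones. We call $\gamma$ \emph{$1/2$-pinched} if
these $2d$ numbers lie in $[a,2a]$ for some $a>0$, which may depend on $\gamma$.
Boland and Katok asked, for complex hyperbolic $X$, whether $1/2$-pinching of the
Lyapunov exponents characterizes $g^t$ among nearby smooth flows. We take the
question from Butler's account in \cite[\S1]{But17}. Pinching is unaffected by
time changes, so the characterization can only hold up to smooth orbit equivalence.

The closest earlier work is due to Butler. Following his theorem in constant
curvature \cite{But18}, he showed in \cite{But17} that $g^t$ is characterized by
the \emph{equality} of all periodic spectra, up to scale, with that of $g^t$. He
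also obtained a partial result on pinching \cite[Theorem 1.7]{But17}: a nearby
metric is symmetric if the exponents of its ``horizontal measure'' are
$1/2$-pinched and, in addition, its ``horizontal dimension'' is at least that of
$X$. Whether the second hypothesis always holds was left open. In the quaternionic
and Cayley cases, Connell--Nguyen--Spatzier \cite{CNS} proved local rigidity among
flows whose slow unstable bundle is smooth along unstable leaves and $C^1$-close
there to the symmetric one. Further rigidity theorems from equalities of periodic
data can be found in \cite{BEHLW,DeW}. The difficulty with pinching is that it is
only an inequality, and that the slow bundle of a perturbation is in general
merely H\"older continuous, so that Lie brackets impose no relations among the
exponents. \medskip

Our main result answers the question for all three families of symmetric spaces.

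\begin{mainthm}\label{main:rigidity}
Let $0<\alpha\le1$. There is a $C^{1+\alpha}$-neighbourhood $\UU$ of $Z_0$ in the
space of smooth vector fields on $SX$ such that, for the flow $f^t$ of any
$Z\in\UU$, the following are equivalent:
\begin{enumerate}
\item every periodic orbit of $f^t$ is $1/2$-pinched;
\item for every periodic orbit $\gamma$ there is $\omega(\gamma)>0$ with
$\lambda_i^\pm(\gamma)=\omega(\gamma)\chi_i$ for all $i$;
\item $f^t$ is smoothly orbit equivalent to $g^t$.
\end{enumerate}
\end{mainthm}

The new implication is $(1)\Rightarrow(2)$, while $(2)\Rightarrow(3)$ is Butler's
theorem. The flow is not assumed to preserve a volume or a contact form. For
geodesic flows we obtain the following statement.

\begin{mainthm}\label{main:metric}
Let $0<\alpha\le 1$. A smooth metric on $X$ sufficiently $C^{2+\alpha}$-close to the
symmetric one is either homothetic to it or has a closed geodesic $\gamma$ with
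$\lambda_d^+(\gamma)>2\lambda_1^+(\gamma)$.
\end{mainthm}

Both theorems are deduced in Subsection \ref{subsec:proofs} from the case $\eta=0$
of a stability estimate, which concerns only the unstable exponents and does not
rely on \cite{But17}.

\begin{mainthm}\label{main:stability}
Let $0<\alpha\le1$. There are a $C^{1+\alpha}$-neighbourhood $\UU$ of $Z_0$ and
constants $C,\beta>0$ with the following property. If $Z\in\UU$ and $\eta\ge0$ are
such that $\lambda_d^+(\gamma)\le(2+\eta)\lambda_1^+(\gamma)$ for every periodic
orbit $\gamma$, then
\[
 \left|\frac{\lambda_i^+(\gamma)}{\lambda_1^+(\gamma)}-\chi_i\right|\le C\eta^\beta
 \qquad\text{for every periodic orbit $\gamma$ and every $i$.}
\]
\end{mainthm}

Let us outline the argument for $\eta=0$. We multiply the inverse derivative on
the slow unstable bundle by the square root of the mean expansion on the fast
bundle. Pinching says that the resulting cocycle $D$ has spectral radius at most
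$1$ around every cycle, and we must show that it does not decrease volume. In
Section \ref{sec:cocycles} we replace the condition on cycles by a pointwise one,
by constructing norms which $D$ does not expand. For scalar cocycles this is the
positive Liv\v{s}ic theorem \cite{LT05}, which Guillarmou--Lefeuvre \cite{GL19}
used to derive local rigidity from an inequality between marked length spectra.
For matrices, such extremal norms go back to Barabanov \cite{Bar88} and were
developed for fiber-bunched cocycles by Bochi--Garibaldi \cite{BG19}. Our
observation is that, in the inertia ellipsoids of these norms, the failure of $D$
to be conformal is bounded \emph{pointwise} by its loss of volume. Parallel
transport averages out the first order effect of the former, so the latter wins.
If any volume is lost, it follows that the $Q$-th powers of the diameters of the
unstable Markov cells have an exponentially small sum, where $Q=h+2v$. In Section
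\ref{sec:flows} we rule this out with the length--volume method of Pansu
\cite{Pan89}. This step takes the place of Butler's hypothesis on the horizontal
dimension. \medskip

The scope of these results deserves a comment. The formulation of the
Boland--Katok question in \cite{But17} specifies neither the topology nor the
invariant measures. We assume pinching on all periodic orbits, and Example
\ref{ex:volume} shows that pinching for the Liouville measure alone would not
suffice. Our proof uses H\"older control of the derivative, and we make no claim
about $C^1$-neighbourhoods or about flows far from $g^t$. Nor do we decide Butler's
question on the horizontal dimension of an arbitrary nearby metric.

\section{Preliminaries}

In this section we fix notation and collect the facts from hyperbolic dynamics
that we need. General references are \cite{Bal00,FH19,PP90}.

\subsection{Subshifts and weights}

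Let $\Sigma\subseteq\{1,\dots,m\}^{\Z}$ be a transitive subshift of finite type with
shift $\sigma$, and let $\Sigma^+$ be its one-sided version. We regard functions on
$\Sigma^+$ as functions on $\Sigma$. For $0<\theta<1$ and a scalar or matrix valued
function $F$ on either space, put
\[
 |F|_\theta=\sup\{\theta^{-n}|F(x)-F(y)| : n\ge0,\ x_k=y_k\text{ for }|k|<n\},
 \qquad \|F\|_\theta=\|F\|_\infty+|F|_\theta .
\]
Directly from the definition,
\begin{equation}\label{eq:interpolation}
 |F|_{\sqrt\theta}^2\le 2\|F\|_\infty|F|_\theta .
\end{equation}
For a real function $\varphi$ we write $\varphi_n=\sum_{k=0}^{n-1}\varphi\circ\sigma^k$,
and $\Pr(\varphi)$ denotes its topological pressure.

A \emph{weight} is a H\"older function $p:\Sigma^+\to(0,1]$ with
$\sum_{\sigma y=x}p(y)=1$ for all $x$. For weights we use the multiplicative
notation $p_n=\prod_{k=0}^{n-1}p\circ\sigma^k$. Each weight has an associated
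$\sigma$-invariant probability measure $\mu$ satisfying
\begin{equation}\label{eq:stationary}
 \int\sum_{\sigma y=x}p(y)F(y)\,d\mu(x)=\int F\,d\mu\qquad(F\in C(\Sigma^+)).
\end{equation}
Every nonempty cylinder $[w]$ of length $n$ satisfies
\begin{equation}\label{eq:cylinder}
 \mu[w]\ge m^{-1}(\min p)^{n+m}.
\end{equation}
Indeed, choose a symbol $b$ with $\mu[b]\ge1/m$, extend $w$ by at most $m$ symbols so
that it can be followed by $b$, and iterate \eqref{eq:stationary}. In particular
$\mu$ has full support.

Sinai's lemma and the Ruelle--Perron--Frobenius theorem give the following
normalization; see \cite[Chapters 1--3]{PP90} and \cite[Chapter 1]{Bal00}.

\begin{thm}\label{thm:rpf}
Let $\varphi:\Sigma\to\R$ satisfy $\|\varphi\|_\theta\le K$. Then
$\varphi-\Pr(\varphi)=\log p+u\circ\sigma-u$ for a continuous function $u$ and a
weight $p$, and $\|\log p\|_{\sqrt\theta}$ is bounded in terms of $\Sigma$, $\theta$ and $K$.
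\end{thm}

We also use a special case of a theorem of Kalinin.

\begin{thm}\label{thm:kalinin}\cite[Theorem 1.3]{Kal11}
Let $F:\Sigma\to\GL_h(\R)$ be H\"older and put $F^{(n)}(x)=F(\sigma^{n-1}x)\cdots F(x)$.
If $F^{(n)}(x)$ has spectral radius at most $1$ whenever $\sigma^nx=x$, then
$\sup_{n,x}s^n\|F^{(n)}(x)\|<\infty$ for every $0<s<1$.
\end{thm}

\subsection{The geodesic flow and its perturbations}\label{subsec:coding}

The tangent bundle of $SX$ splits as $H\oplus V\oplus E^s\oplus\R Z_0$, with $H$ and
$V$ of ranks $h$ and $v$. For $t>0$, the derivative of $g^t$ multiplies lengths by
$e^t$ in $H$, by $e^{2t}$ in $V$, and by at most $e^{-t}$ in $E^s$. Each strong
unstable leaf is a copy of a two-step nilpotent group $\mathsf N$, on which $H$ is
the left-invariant horizontal distribution. The flow multiplies the
Carnot--Carath\'eodory distance $d_{CC}$ by $e^t$, and a $d_{CC}$-ball of radius
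$\rho$ has Haar measure proportional to $\rho^Q$, where
\[ Q=h+2v>h. \]
The topological entropy of $g^t$ is $Q$, attained by the Liouville measure.

Fix a Markov family of small size for $g^t$ \cite{Bow73,BR75}. It consists of smooth
transverse discs $\mathcal S_1,\dots,\mathcal S_m$, which we identify with discs in
$\R^{2d}$, and of proper rectangles $\mathcal R_i$ in their interiors. It gives a
transitive subshift $\Sigma$ and H\"older maps $\pi:\Sigma\to\bigcup_i\mathcal R_i$ and
$r:\Sigma\to(0,\infty)$ with $\pi x\in\mathcal R_{x_0}$ and $g^{r(x)}\pi x=\pi\sigma x$.
The suspension flow under $r$ maps onto $g^t$ in a finite-to-one way. We have
$\Pr(-Qr)=0$, and the suspension of the equilibrium state of $-Qr$ is mapped
isomorphically onto the Liouville measure. The image under $\pi$ of
\[ \Sigma^u(x)=\{y\in\Sigma: y_k=x_k\text{ for all }k\le0\} \]
is the unstable slice of $\mathcal R_{x_0}$ through $\pi x$. It has nonempty interior
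in the intersection of $\mathcal S_{x_0}$ with the local weak unstable leaf.

For $Z$ near $Z_0$ and an admissible pair $ij$, the Poincar\'e map $P_{ij}$ of $f^t$
from $\mathcal S_i$ to $\mathcal S_j$ is defined on a fixed neighbourhood of
$\pi\{x:x_0=i,\,x_1=j\}$. We record structural stability in the form that we use.

\begin{prop}\label{prop:persistence}
There are a $C^{1+\alpha}$-neighbourhood $\UU$ of $Z_0$ and constants $\theta$, $K$
such that the following hold for $Z\in\UU$.
\begin{enumerate}
\item There are continuous maps $\psi_i:\mathcal R_i\to\mathcal S_i$ and
$r^f:\Sigma\to(0,\infty)$ such that $\pi^fx=\psi_{x_0}(\pi x)$ satisfies
$f^{r^f(x)}\pi^fx=P_{x_0x_1}(\pi^fx)=\pi^f\sigma x$. The suspension flow under $r^f$
maps onto $f^t$ in a finite-to-one way.
\item There is a field of frames $\Theta:\Sigma\to\GL_{2d}(\R)$ such that
\[ \Theta(\sigma x)^{-1}\,dP_{x_0x_1}(\pi^fx)\,\Theta(x)=A(x)\oplus B(x)\oplus E(x), \]
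with blocks of sizes $h$, $v$ and $d$.
\item The functions $\pi^f$, $\Theta^{\pm1}$, $A^{\pm1}$ and $B^{\pm1}$ have
$\|\cdot\|_\theta$-norm at most $K$.
\item As $Z\to Z_0$, the maps $\psi_i$ converge uniformly to the inclusions and
$r^f,A,B,E$ converge uniformly to $r,A_0,B_0,E_0$. Here $A_0,B_0,E_0$ are the matrices
of $dg^{r}$ on $H,V,E^s$ in orthonormal frames along $\pi$.
\end{enumerate}
\end{prop}

\begin{proof}
By structural stability there is a homeomorphism of $SX$, close to the identity,
taking orbits of $g^t$ to orbits of $f^t$ \cite{FH19}. Following it by the
projection onto $\mathcal S_i$ along $f^t$ gives $\psi_i$. The splitting
$H\oplus V\oplus E^s$ of the normal bundle of the flow is dominated, so it has a
continuation along $\pi^f$ depending continuously on $Z$ \cite{HPS77}. As $\Sigma$ is
totally disconnected, the three unperturbed bundles have H\"older orthonormal
frames along $\pi$. Projecting them to the perturbed bundles gives $\Theta$.

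For the uniformity in (3), suppose that $x_k=y_k$ for $|k|<n$. The points $\pi^fx$ and
$\pi^fy$ follow the same Poincar\'e maps for $n-1$ steps in both directions. These
maps are uniformly hyperbolic, so the two points are exponentially close in $n$,
uniformly in $Z$. By domination, the invariant subspaces at $x$ are determined, up to
an error exponentially small in $n'$, by the derivatives at $\pi^f\sigma^kx$ with
$|k|\le n'$. The maps $P_{ij}$ are bounded in $C^{1+\alpha}$, so taking $n'$ to be a
small fixed multiple of $n$ shows that the subspaces at $x$ and $y$ are also
exponentially close, uniformly in $Z$.
\end{proof}

The matrices $O=e^{r}A_0^{-1}$ are orthogonal and describe parallel transport in $H$.

\begin{lemma}\label{lem:moore}
A continuous function $F$ on $\Sigma\times\Sph^{h-1}$ with
$F(x,O(x)\xi)=F(\sigma x,\xi)$ for all $x$ and $\xi$ is constant.
\end{lemma}

\begin{proof}
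Through the frames and the coding, $F$ defines a measurable function on the unit
sphere bundle of $H$, invariant under the flow $e^{-t}dg^t$. Let $G$ be the identity
component of the isometry group of the universal cover of $X$, and let
$\Gamma_0=\pi_1(X)\cap G$. The stabilizer in $G$ of a unit tangent vector acts
transitively on the unit sphere of $H$: its image contains $\mathrm U(h/2)$,
$\mathrm{Sp}(h/4)$ or $\mathrm{Spin}(7)$ in the three cases. Our flow is therefore a
factor of the action of an unbounded one-parameter subgroup on $\Gamma_0\backslash G$,
which is ergodic by Moore's theorem \cite{Moo66}. Hence $F$ is constant almost
everywhere for a measure of full support, and so everywhere.
\end{proof}

\section{Almost orthogonal cocycles and the cycle condition}\label{sec:cocycles}

This section contains the main estimate. It concerns only matrix cocycles over
$\Sigma^+$, and here $Q$ may be any real number larger than $h$.

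\subsection{Definitions and statement}

For $D:\Sigma^+\to\GL_h(\R)$ we write
\[ D_n(y)=D(y)D(\sigma y)\cdots D(\sigma^{n-1}y), \]
and think of $D(y)$ as carrying vectors from $\sigma y$ back to $y$.

\begin{definition}
We say that $D$ satisfies the \emph{cycle condition} if $D_n(y)$ has spectral radius
at most $1$ whenever $\sigma^ny=y$. A H\"older map $O:\Sigma^+\to\mathrm O(h)$ is
\emph{sphere-transitive} if every continuous function $F$ on
$\Sigma^+\times\Sph^{h-1}$ with $F(y,O(y)\xi)=F(\sigma y,\xi)$ is constant.
\end{definition}

\begin{thm}\label{thm:cocycle}
Let $O$ be sphere-transitive with $\|O\|_\theta\le K$, and let $Q>h$. There are
$\varepsilon,c,C>0$ and $\beta\in(0,1]$ with the following property. Suppose that
$D$ satisfies the cycle condition, that $p$ is a weight, and that
\[ \|D\|_\theta\le K,\qquad\|\log p\|_\theta\le K,\qquad\|D-O\|_\infty\le\varepsilon. \]
Then there is a number $\Delta\ge0$ such that
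\begin{enumerate}
\item for all $x\in\Sigma^+$ and $n\ge1$,
\[ \sum_{\sigma^ny=x}p_n(y)\frac{\|D_n(y)\|^Q}{|\det D_n(y)|}\le Ce^{-c\Delta n}; \]
\item if $\sigma^ny=y$, all eigenvalues of $D_n(y)$ have modulus in
$[e^{-C\Delta^\beta n},1]$.
\end{enumerate}
\end{thm}

\begin{example}
Some hypothesis on $O$ is needed. The constant cocycle
$D=\operatorname{diag}(1,e^{-t})$, with $t>0$ small, is close to $O=I$ and satisfies
the cycle condition, but the sum in (1) equals $e^{tn}$.
\end{example}

For the rest of the section, $D$ and $p$ are as in Theorem \ref{thm:cocycle} and
$\varepsilon$ is small. Constants $c,C>0$ and implied constants depend only on
$\Sigma^+$, $O$, $\theta$, $K$ and $Q$. We write $o(1)$ for quantities tending to $0$
with $\varepsilon$, uniformly in $D$, $p$ and the point of $\Sigma^+$.

\subsection{From cycles to a pointwise bound}

We first construct an extremal norm. We include the proof because we need the norm
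to be close to the Euclidean one.

\begin{lemma}\label{lem:extremal}
cf.\ \cite{BG19}. There are norms $(N_x)_{x\in\Sigma^+}$ on $\R^h$ such that
\begin{enumerate}
\item $N_y(D(y)\xi)\le N_{\sigma y}(\xi)$ for all $y$ and $\xi$;
\item $|N_x(\xi)-N_{x'}(\xi)|\le C\theta^k|\xi|$ if $x$ and $x'$ share their first $k$ symbols;
\item $|N_x(\xi)-|\xi||\le o(1)|\xi|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Lambda=\max(\|D\|_\infty,\|D^{-1}\|_\infty)$. We may assume that
$\Lambda^2\theta\le\sqrt\theta$. Let $x,x'$ share their first $k\ge1$ symbols, and let
$y=wx$ and $y'=wx'$ for a word $w$ of length $n$. We claim that
\begin{equation}\label{eq:distortion}
 \|D_n(y)^{-1}D_n(y')-I\|\le C\theta^k.
\end{equation}
To see this, let $F_j=D_j(\sigma^{n-j}y)^{-1}D_j(\sigma^{n-j}y')$, so that $F_0=I$. The
sequences $\sigma^{n-j}y$ and $\sigma^{n-j}y'$ share their first $j+k$ symbols. Hence
$\|F_j-F_{j-1}\|\le K\Lambda^{2j}\theta^{j+k}\le K\theta^{k+j/2}$, and summing over $j$
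gives \eqref{eq:distortion}.

For $0<s<1$ define
\[ N^s_x(\xi)=\sup_{n\ge0}\ \max_{\sigma^ny=x}s^n|D_n(y)\xi|,
 \qquad m_s=\sup_{x,\,|\xi|=1}N^s_x(\xi). \]
Theorem \ref{thm:kalinin}, applied to the transpose of $D$, shows that
$1\le m_s<\infty$. By construction $sN^s_y(D(y)\xi)\le N^s_{\sigma y}(\xi)$, and
\eqref{eq:distortion} gives $N^s_{x'}(\xi)\le N^s_x(\xi)+C\theta^km_s|\xi|$. The
functions $N^s/m_s$ are thus equicontinuous on $\Sigma^+\times\Sph^{h-1}$. A limit along
a sequence $s\to1$ is a family of seminorms $N$ which satisfies (1) and (2) and has
maximum $1$ on $\Sigma^+\times\Sph^{h-1}$.

It remains to prove (3), which also shows that each $N_x$ is a norm. If (3) failed,
there would be cocycles converging uniformly to $O$ whose seminorms stay at a
definite distance from the Euclidean norm. By (2), a subsequence of these converges
uniformly on $\Sigma^+\times\Sph^{h-1}$ to a function $N^\infty$ with maximum $1$ and
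$N^\infty_y(O(y)\xi)\le N^\infty_{\sigma y}(\xi)$. The two sides have the same integral
against the product of a fully supported invariant measure and the uniform measure
on the sphere, so they are equal everywhere. Sphere-transitivity gives
$N^\infty\equiv1$, a contradiction.
\end{proof}

We now replace each norm by its inertia ellipsoid, a variant of the
Binet--Legendre construction \cite{MT12}. We choose this ellipsoid because, for
nested bodies, its variation is bounded by a multiple of the difference of volumes.

\begin{prop}\label{prop:normalform}
There is a map $J$ from $\Sigma^+$ to positive definite matrices, with $J=I+o(1)$,
such that
\[ \tilde D(y):=J(y)^{-1/2}D(y)J(\sigma y)^{1/2}=e^{-\delta(y)/h}\,e^{q(y)}R(y), \]
where $R(y)$ is orthogonal, $q(y)$ is symmetric and traceless, $\delta(y)\ge0$, and
\begin{equation}\label{eq:pointwise}
 \|q(y)\|\le C\delta(y)\qquad\text{for all }y.
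\end{equation}
The functions $\delta$, $q$ and $R-O$ have $\|\cdot\|_\theta$-norm at most $C$ and
$\|\cdot\|_{\sqrt\theta}$-norm $o(1)$.
\end{prop}

\begin{proof}
For a symmetric convex body $\Omega\subset\R^h$, let $|\Omega|$ be its volume divided by
that of the unit ball, and put
\[ \mathcal I(\Omega)=\int_\Omega\xi\xi^{\mathsf T}\,d\xi,\qquad
 \mathcal J(\Omega)=|\Omega|^{2/h}\,(\det\mathcal I(\Omega))^{-1/h}\,\mathcal I(\Omega). \]
Then $\mathcal J$ of the unit ball is $I$, and
\[ \det\mathcal J(\Omega)=|\Omega|^2,\qquad
 \mathcal J(T\Omega)=T\mathcal J(\Omega)T^{\mathsf T}\quad(T\in\GL_h(\R)). \]
Suppose that $\Omega\subseteq\Omega'$ both lie between the balls of radii $1/2$ and $2$.
Then $\|\mathcal I(\Omega')-\mathcal I(\Omega)\|\le C(|\Omega'|-|\Omega|)$. The pairs
$(|\Omega|,\mathcal I(\Omega))$ range over a compact set on which the formula for
$\mathcal J$ is Lipschitz, so
\begin{equation}\label{eq:nested}
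 \|\mathcal J(\Omega')-\mathcal J(\Omega)\|\le C\log\frac{|\Omega'|}{|\Omega|}.
\end{equation}

Let $\Omega_x$ be the unit ball of $N_x$ and $J(x)=\mathcal J(\Omega_x)$. Lemma
\ref{lem:extremal}(1) says that $D(y)\Omega_{\sigma y}\subseteq\Omega_y$. Hence
\[ \delta(y):=\log\frac{|\Omega_y|}{|D(y)\Omega_{\sigma y}|}\ge0,
 \qquad |\det\tilde D(y)|=e^{-\delta(y)}. \]
By \eqref{eq:nested}, the matrix
\[ \tilde D(y)\tilde D(y)^{\mathsf T}
 =J(y)^{-1/2}\,\mathcal J(D(y)\Omega_{\sigma y})\,J(y)^{-1/2} \]
is within $C\delta(y)$ of $I$. The polar decomposition of $\tilde D$ therefore has the
stated form, with $q=\frac12\log(\tilde D\tilde D^{\mathsf T})+\frac\delta hI$
satisfying \eqref{eq:pointwise}. In polar coordinates, parts (2) and (3) of Lemma
\ref{lem:extremal} give $\|J\|_\theta\le C$ and $J=I+o(1)$. So $\delta$, $q$ and $R-O$ are
bounded in $\|\cdot\|_\theta$ and are uniformly $o(1)$. Now apply
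\eqref{eq:interpolation}.
\end{proof}

\subsection{Averaging the nonconformal part}

The constant in \eqref{eq:pointwise} is not small, so the loss of volume does not
dominate $q$ at each step. We remove the first order effect of $q$ by solving a
linear equation. Put $\vartheta=\sqrt\theta$, and let $\mathcal B$ be the Banach space of
maps $S$ from $\Sigma^+$ to symmetric $h\times h$ matrices with
$\|S\|_\vartheta<\infty$. In this subsection matrices carry the Hilbert--Schmidt norm.
Define
\[ \LL_{p,R}S(x)=\sum_{\sigma y=x}p(y)R(y)^{\mathsf T}S(y)R(y). \]
If $\mu$ is the measure associated with $p$, then \eqref{eq:stationary} gives
\begin{equation}\label{eq:trace}
 \int\tr(\LL_{p,R}S)\,d\mu=\int\tr S\,d\mu.
\end{equation}

\begin{lemma}\label{lem:corrector}
For every $F\in\mathcal B$ there are $S\in\mathcal B$ and $b\in\R$ with
\[ S-\LL_{p,R}S+bI=F,\qquad\|S\|_\vartheta\le C\|F\|_\vartheta. \]
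\end{lemma}

\begin{proof}
Fix $x^\circ\in\Sigma^+$ and consider the operator
\[ \mathcal T_{p,R}(S,b)=\bigl(S-\LL_{p,R}S+bI,\ \tr S(x^\circ)\bigr) \]
on $\mathcal B\oplus\R$. We first show that $\mathcal T_{p,O}$ is invertible. Pairing the
preimages of nearby points gives, for $\LL=\LL_{p,O}$,
\[ \|\LL S\|_\infty\le\|S\|_\infty,\qquad
 |\LL S|_\vartheta\le\vartheta|S|_\vartheta+C\|S\|_\infty. \]
The unit ball of $\mathcal B$ is compact in the uniform norm, so by Hennion's theorem
\cite{Hen93} these inequalities bound the essential spectral radius of $\LL$ by
$\vartheta$. Thus $1-\LL$, and with it $\mathcal T_{p,O}$, is Fredholm of index zero.

Let $(S,b)$ lie in the kernel of $\mathcal T_{p,O}$. By \eqref{eq:trace}, $b=0$, so
$S=\LL S$. It follows that
\[ \sum_{\sigma y=x}p(y)\bigl|O(y)^{\mathsf T}S(y)O(y)-S(x)\bigr|^2
 =\sum_{\sigma y=x}p(y)|S(y)|^2-|S(x)|^2. \]
The right side has integral zero by \eqref{eq:stationary}. Since $\mu$ has full
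support, $O(y)^{\mathsf T}S(y)O(y)=S(\sigma y)$ for all $y$. By sphere-transitivity
$\langle S(x)\xi,\xi\rangle$ is constant on $\Sigma^+\times\Sph^{h-1}$, so $S$ is a
constant multiple of $I$. As $\tr S(x^\circ)=0$, we get $S=0$. Hence
$\mathcal T_{p,O}$ is invertible.

The operator $\mathcal T_{p,R}$ depends continuously on $(p,R)$ in the norm
$\|\cdot\|_\vartheta$, and the weights with $\|\log p\|_\theta\le K$ form a compact set
in that norm by \eqref{eq:interpolation}. Since $\|R-O\|_\vartheta=o(1)$, the
operators $\mathcal T_{p,R}$ have uniformly bounded inverses when $\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cocycle}]
Put
\[ \Delta=\int\delta\,d\mu,\qquad\kappa=\frac Qh-1>0,\qquad
 M=Qq-\frac\kappa2\,\delta I. \]
Then $\|M\|_\vartheta=o(1)$. Apply Lemma \ref{lem:corrector} to $F=\LL_{p,R}M$. Since
$q$ is traceless, \eqref{eq:trace} gives $b=-\kappa\Delta/2$. Thus
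\begin{equation}\label{eq:corrector}
 \LL_{p,R}(S+M)=S-\frac{\kappa\Delta}2I,\qquad\|S\|_\infty=o(1).
\end{equation}
For $\xi\ne0$ define
\[ \Phi(x,\xi)=|\xi|^Q+|\xi|^{Q-2}\langle S(x)\xi,\xi\rangle. \]
This function is homogeneous of degree $Q$ in $\xi$ and lies between
$\frac12|\xi|^Q$ and $2|\xi|^Q$. Let $u$ be a unit vector, and evaluate $q$, $S$,
$\delta$ and $M$ at $y$. Taylor's formula and \eqref{eq:pointwise} give
\[ \bigl|\Phi(y,e^{q}u)-1-\langle(S+Qq)u,u\rangle\bigr|
 \le C|q|\,(|q|+|S|)\le o(1)\,\delta. \]
The error is small \emph{relative to} $\delta(y)$, however small $\delta(y)$ may be.
Consequently, for small $\varepsilon$,
\begin{align}
 e^{-\kappa\delta}\Phi(y,e^qu)
 &\le1+\langle(S+Qq)u,u\rangle-\kappa\delta+o(1)\,\delta\notag\\
 &\le1+\langle(S+M)u,u\rangle.\label{eq:onestep}
\end{align}
For $u=R(y)\xi$ with $|\xi|=1$, the left side of \eqref{eq:onestep} equals
$\Phi(y,\tilde D(y)\xi)/|\det\tilde D(y)|$. Summing over preimages and using
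\eqref{eq:corrector}, we find
\[ \sum_{\sigma y=x}p(y)\frac{\Phi(y,\tilde D(y)\xi)}{|\det\tilde D(y)|}
 \le\Phi(x,\xi)-\frac{\kappa\Delta}2\le e^{-\kappa\Delta/4}\,\Phi(x,\xi). \]
By homogeneity the outer inequality holds for all $\xi\neq0$, so it can be iterated:
\[ \sum_{\sigma^ny=x}p_n(y)\frac{|\tilde D_n(y)\xi|^Q}{|\det\tilde D_n(y)|}
 \le4e^{-\kappa\Delta n/4}|\xi|^Q. \]
Sum over an orthonormal basis and use
$\tilde D_n(y)=J(y)^{-1/2}D_n(y)J(\sigma^ny)^{1/2}$. This proves (1).

For (2), let $\bar\delta=\max\delta=o(1)$, and suppose that $\bar\delta>0$. Since
$|\delta|_\theta\le C$, we have $\delta\ge\bar\delta/2$ on a cylinder of length at most
$C+C\log(1/\bar\delta)$. By \eqref{eq:cylinder}, $\Delta\ge c\bar\delta^{1/\beta}$ for a
constant $\beta\in(0,1]$. So $\bar\delta\le C\Delta^\beta$, which also holds if
$\bar\delta=0$. If $\sigma^ny=y$, then $|\det D_n(y)|=e^{-\delta_n(y)}\ge e^{-n\bar\delta}$.
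All eigenvalues of $D_n(y)$ have modulus at most $1$, so each has modulus at least
$|\det D_n(y)|$.
\end{proof}

\section{Flows near a locally symmetric geodesic flow}\label{sec:flows}

We return to the setting of Subsection \ref{subsec:coding}, with $Q=h+2v$. Fix
$\tau>0$ with $(1+\alpha)(1-\tau)>1+\tau$. By Proposition \ref{prop:persistence}(4),
we may shrink $\UU$ so that
\begin{equation}\label{eq:rates}
 \|E\|,\ \|A^{-1}\|\le e^{-(1-\tau)r},\qquad
 \|A\|\le e^{(1+\tau)r}<\|B^{-1}\|^{-1}
\end{equation}
at every point of $\Sigma$. We write $A^{(n)}(x)=A(\sigma^{n-1}x)\cdots A(x)$, and
likewise for other cocycles. No pinching is assumed until Subsection
\ref{subsec:proofs}.

\subsection{A length--volume inequality}

We begin by bounding the diameter of an unstable Markov cell of $f^t$.

\begin{lemma}\label{lem:diameter}
If $n\ge1$ and $y,y'\in\Sigma$ satisfy $y_k=y'_k$ for all $k\le n$, then
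\[ |\pi^fy-\pi^fy'|\le C\|A^{(n)}(y)^{-1}\|. \]
\end{lemma}

\begin{proof}
For $k\le n$ put $\xi_k=\Theta(\sigma^ky)^{-1}(\pi^f\sigma^ky'-\pi^f\sigma^ky)$, and write
$\xi_k=(\xi_k^u,\xi_k^s)\in\R^d\oplus\R^d$. Let $T=A\oplus B$. Proposition
\ref{prop:persistence} and Taylor's formula give $|\xi_k|\le C\theta^{n-k}$ and, for $k<n$,
\[ \xi_{k+1}=(T\oplus E)(\sigma^ky)\,\xi_k+e_k,\qquad
 |e_k|\le C|\xi_k|^{1+\alpha}\le C\theta^{\alpha(n-k)}|\xi_k|. \]
Let $n_0$ be a large constant. For $k<n-n_0$ the error $e_k$ is so small that, by
\eqref{eq:rates}, the inequality $|\xi^s_{k+1}|>|\xi^u_{k+1}|$ implies both
$|\xi^s_k|>|\xi^u_k|$ and $|\xi_k^s|\ge(1+c)|\xi^s_{k+1}|$. The vectors $\xi_k$ stay
bounded as $k\to-\infty$. Hence $|\xi^s_k|\le|\xi^u_k|$ for all $k\le n-n_0$, and for these $k$
\[ |\xi^u_{k+1}|\ge e^{(1-\tau)r(\sigma^ky)}\bigl(1-C\theta^{\alpha(n-k)}\bigr)|\xi^u_k|. \]
Put $t_k=r_n(y)-r_k(y)$. Multiplying these inequalities, and using boundedness for
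the last $n_0$ indices, we obtain
\[ |\xi_k|\le Ce^{-(1-\tau)t_k}\qquad(0\le k\le n). \]
By \eqref{eq:rates} and the identity
$A^{(k)}(y)^{-1}=A^{(n)}(y)^{-1}A^{(n-k)}(\sigma^ky)$,
\[ \|T^{(k)}(y)^{-1}\|=\|A^{(k)}(y)^{-1}\|\le e^{(1+\tau)t_k}\|A^{(n)}(y)^{-1}\|. \]
Variation of constants now gives
\begin{align*}
 |\xi_0^u|&=\Bigl|T^{(n)}(y)^{-1}\xi^u_n-\sum_{k=0}^{n-1}T^{(k+1)}(y)^{-1}e_k^u\Bigr|\\
 &\le C\|A^{(n)}(y)^{-1}\|\sum_{k=0}^{n}e^{((1+\tau)-(1+\alpha)(1-\tau))t_k}.
\end{align*}
The sum is bounded by the choice of $\tau$, since $t_k\ge(n-k)\min r$. For $n\ge n_0$
we have $|\xi_0^s|\le|\xi_0^u|$, and the lemma follows. For $n<n_0$ it holds after
enlarging $C$.
\end{proof}

Fix $x^\circ\in\Sigma$ and, for each symbol $b$, a sequence $z^b\in\Sigma^+$ starting
with $b$. The set
\[ Y_n=\{y\in\Sigma^u(x^\circ):(y_n,y_{n+1},\dots)=z^{y_n}\} \]
contains exactly one point from each of the cells
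$[y]_n=\{y'\in\Sigma:y'_k=y_k\text{ for }k\le n\}$ that partition $\Sigma^u(x^\circ)$.
For a function $F\ge0$ on $\Sigma^+$,
\begin{equation}\label{eq:representatives}
 \sum_{y\in Y_n}F(y)\le\sum_{b=1}^m\ \sum_{\sigma^ny=z^b}F(y).
\end{equation}

\begin{prop}\label{prop:lengthvolume}
cf.\ \cite{Pan89}. If $\UU$ is small enough, there is $c>0$ such that, for all
$Z\in\UU$ and $n\ge1$,
\[ \sum_{y\in Y_n}\|A^{(n)}(y)^{-1}\|^Q\ge c. \]
\end{prop}

\begin{proof}
Identify the strong unstable leaf of $g^t$ through $\pi x^\circ$ with $\mathsf N$. For
$y\in\Sigma^u(x^\circ)$, let $\zeta(y)\in\mathsf N$ be the projection of $\pi y$ to this
leaf along $g^t$. This projection is a homeomorphism of the unstable slice onto a
compact set $\mathsf W\subset\mathsf N$ with nonempty interior. Since
$\pi^f=\psi_{x^\circ_0}\circ\pi$ on $\Sigma^u(x^\circ)$, the formula
$\Psi(\zeta(y))=\pi^fy$ defines a continuous map $\Psi:\mathsf W\to\R^{2d}$. As
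$Z\to Z_0$, it converges uniformly to an injective map.

Choose a closed ball $\mathsf B\subset\mathsf N$, a horizontal unit vector $\mathsf e$ in
the Lie algebra and $\ell>0$ so that the horizontal segments
\[ L_z=\{z\exp(s\mathsf e):0\le s\le\ell\}\qquad(z\in\mathsf B) \]
lie in $\mathsf W$. For small $\UU$, the images under $\Psi$ of the two endpoints of each
$L_z$ are at distance at least $c$.

The compact sets $\mathsf W_y=\zeta([y]_n)$, $y\in Y_n$, cover $\mathsf W$. By Lemma
\ref{lem:diameter}, $\Psi(\mathsf W_y)$ has diameter at most $Ca_y$, where
$a_y=\|A^{(n)}(y)^{-1}\|$. The diameter of a connected set is at most the sum of the
diameters of finitely many closed sets covering it. Applying this to $\Psi(L_z)$ gives
\begin{equation}\label{eq:length}
 \sum_{y\in Y_n:\ \mathsf W_y\cap L_z\ne\emptyset}a_y\ge c\qquad(z\in\mathsf B).
\end{equation}

The set $\pi\sigma^n[y]_n$ is an unstable slice of a rectangle, so
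$g^{r_n(y)}\mathsf W_y$ has bounded diameter in its strong unstable leaf. Hence
$\mathsf W_y$ lies in a $d_{CC}$-ball of radius $\rho_y=Ce^{-r_n(y)}$. If $L_z$ meets this
ball, then $z\exp(s\mathsf e)$ lies in the concentric ball of radius $2\rho_y$ for all $s$
in a subinterval of $[0,\ell+\rho_y]$ of length $\rho_y$. Fubini's theorem and the right
invariance of Haar measure give
\[ \rho_y\vol\{z:\mathsf W_y\cap L_z\ne\emptyset\}\le C(\ell+\rho_y)\rho_y^Q\le C\rho_y^Q. \]
Integrating \eqref{eq:length} over $\mathsf B$ and using H\"older's inequality, we get
\[ c\le\sum_{y\in Y_n}a_y\rho_y^{Q-1}
 \le\Bigl(\sum_{y\in Y_n}a_y^Q\Bigr)^{1/Q}\Bigl(\sum_{y\in Y_n}\rho_y^Q\Bigr)^{1-1/Q}. \]
Finally $\sum_y\rho_y^Q\le C$, by Theorem \ref{thm:rpf} and
\eqref{eq:representatives}, because $\Pr(-Qr)=0$.
\end{proof}

\subsection{Rigidity and stability of pinching}\label{subsec:proofs}

We can now compare the upper bound of Theorem \ref{thm:cocycle} with the lower bound
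of Proposition \ref{prop:lengthvolume}.

\begin{proof}[Proof of Theorem \ref{main:stability}]
Each point $x\in\Sigma$ with $\sigma^nx=x$ gives a periodic orbit of $f^t$, traversed in
time $t=r^f_n(x)$. Every periodic orbit arises in this way, because the coding is
finite-to-one. By \eqref{eq:rates}, the eigenvalues of $A^{(n)}(x)$ have moduli
$e^{t\lambda_i^+}$ with $i\le h$, and those of $B^{(n)}(x)$ have moduli
$e^{t\lambda_i^+}$ with $i>h$. Proposition \ref{prop:persistence}(4) shows that
$\lambda_i^+\to\chi_i$ as $Z\to Z_0$, uniformly over periodic orbits. So for any
$\eta_0\in(0,1)$, the hypothesis of the theorem holds with $\eta_0$ on a small enough
$\UU$, and it suffices to treat $\eta\le\eta_0$. Define
\[ \varphi=\frac1v\log|\det B|,\qquad j=\log|\det A|+v\varphi,\qquad
 D=e^{\varphi/(2+\eta)}A^{-1}, \]
so that $j$ is the logarithm of the unstable Jacobian and
$D_n=e^{\varphi_n/(2+\eta)}(A^{(n)})^{-1}$.

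\emph{Step 1: the cocycle.} At a periodic point as above, let $\bar\lambda$ be the mean
of $\lambda^+_{h+1},\dots,\lambda^+_d$. The eigenvalues of $D_n(x)$ have moduli
\begin{equation}\label{eq:moduli}
 \exp\Bigl(t\Bigl(\frac{\bar\lambda}{2+\eta}-\lambda_i^+\Bigr)\Bigr),\qquad1\le i\le h.
\end{equation}
They are at most $1$, since $\bar\lambda\le\lambda_d^+\le(2+\eta)\lambda_1^+$. Moreover
$\|D\|_\theta$ is uniformly bounded, and $D$ converges uniformly to $O=e^rA_0^{-1}$ as
$Z\to Z_0$ and $\eta\to0$. Lemma \ref{lem:onesided} conjugates $D$ and $O$ to cocycles
$D^+$ and $O^+$ over $\Sigma^+$. The cycle condition passes to $D^+$. The cocycle $O^+$ is
sphere-transitive: if $F$ is invariant for $O^+$, then Lemma \ref{lem:moore} applies to
$F(x,U_O(x)\xi)$, where $U_O$ is the orthogonal conjugacy of Lemma \ref{lem:onesided}.

\emph{Step 2: the weight.} An ergodic measure $\nu$ on $\Sigma$ gives an ergodic measure
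for $f^t$ with entropy $\ent(\nu)/\int r^f d\nu$, whose positive exponents have sum
$\int j\,d\nu/\int r^f d\nu$. Ruelle's inequality \cite{Rue78} gives
$\ent(\nu)\le\int j\,d\nu$, so $\Pr(-j)\le0$. Let $p$ be the weight that Theorem
\ref{thm:rpf} associates with $-j$. Then $e^{-j_n}/p_n$ is bounded above, uniformly in
$n$. If $\UU$ and $\eta_0$ are small, Theorem \ref{thm:cocycle} applies to $O^+$, $D^+$ and
$p$, with $\theta^{1/4}$ in place of $\theta$ and with constants independent of $Z$ and
$\eta$. Let $\Delta$ be the number that it provides.

\emph{Step 3: the comparison.} We have
$|\det D_n|=e^{h\varphi_n/(2+\eta)}/|\det A^{(n)}|$ and $Q=h+2v$, and therefore
\[ \|(A^{(n)})^{-1}\|^Q
 =e^{v\eta\varphi_n/(2+\eta)}\;e^{-j_n}\,\frac{\|D_n\|^Q}{|\det D_n|}. \]
Replacing $D$ by $D^+$ changes the right side by a factor bounded independently of $n$.
Proposition \ref{prop:lengthvolume}, the inequality \eqref{eq:representatives} and
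Theorem \ref{thm:cocycle}(1) thus give
\[ 0\le\limsup_{n\to\infty}\frac1n\log\sum_{y\in Y_n}\|A^{(n)}(y)^{-1}\|^Q
 \le\frac{v\eta}{2}\|\varphi\|_\infty-c\Delta. \]
Hence $\Delta\le C\eta$.

Now apply Theorem \ref{thm:cocycle}(2) to the moduli \eqref{eq:moduli}. As $t\ge cn$, every
periodic orbit satisfies
\[ \frac{\bar\lambda}{2+\eta}\le\lambda_1^+\le\lambda_h^+
 \le\frac{\bar\lambda}{2+\eta}+C\eta^\beta. \]
So $\lambda_1^+,\dots,\lambda_h^+$ are within $C\eta^\beta$ of $\lambda_1^+$. The other $v$
exponents are at most $(2+\eta)\lambda_1^+$, and their mean is at least
$(2+\eta)\lambda_1^+-C\eta^\beta$. Each of them is therefore within $C\eta^\beta$ of
$2\lambda_1^+$. Since $\lambda_1^+$ is close to $1$, the theorem follows.
\end{proof}

To pass from periodic data to smooth equivalence we use Butler's results.

\begin{thm}\label{thm:butler}\cite{But17}
Let $X$ be a closed negatively curved locally symmetric space of dimension at least
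$3$, with geodesic flow $g^t$.
\begin{enumerate}
\item Let $f^t$ be a smooth Anosov flow orbit equivalent to $g^t$. If the Lyapunov
spectrum of each periodic orbit of $f^t$ is a positive multiple of that of $g^t$, then
$f^t$ is smoothly orbit equivalent to $g^t$.
\item A closed negatively curved manifold homotopy equivalent to $X$, whose geodesic
flow satisfies the same condition on periodic orbits, is homothetic to $X$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main:rigidity}]
Assume (1). The antipodal map of the fibres of $SX$ conjugates $g^{-t}$ to $g^t$, so it
conjugates $f^{-t}$ to a flow near $g^t$. We may thus apply Theorem
\ref{main:stability} with $\eta=0$ to both $f^t$ and $f^{-t}$. This gives
$\lambda_i^\pm(\gamma)=\omega^\pm(\gamma)\chi_i$ for every periodic orbit $\gamma$. If
all these numbers lie in $[a,2a]$, then $a\le\omega^\pm(\gamma)$ and
$2\omega^\pm(\gamma)\le2a$. So $\omega^+(\gamma)=\omega^-(\gamma)$, and (2) holds.

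Structural stability and Theorem \ref{thm:butler}(1) show that (2) implies (3). A smooth
orbit equivalence conjugates the Poincar\'e maps of corresponding periodic orbits.
It therefore multiplies all exponents of an orbit by the same factor, so (3) implies (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:metric}]
Radial projection onto $SX$ carries the geodesic vector field of a
$C^{2+\alpha}$-close metric to a vector field $C^{1+\alpha}$-close to $Z_0$. For a
geodesic flow $\lambda_i^-=\lambda_i^+$. If $\lambda_d^+\le2\lambda_1^+$ on every closed
geodesic, then Theorem \ref{main:stability} with $\eta=0$ verifies the hypothesis of
Theorem \ref{thm:butler}(2).
\end{proof}

\subsection{Pinching for the Liouville measure}

We close with an example showing that the periodic orbits in Theorem
\ref{main:rigidity} cannot be replaced by the Liouville measure.

\begin{example}\label{ex:volume}
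Let $X$ be a quotient of complex hyperbolic space by holomorphic isometries, so that
$Q=h+2$. The unit tangent bundles of the complex geodesics foliate $SX$. They are the
orbits of a volume-preserving right action of $\mathrm{SL}_2(\R)$, in which
$\operatorname{diag}(e^t,e^{-t})$ acts as $g^t$ and $\mathrm{SO}(2)$ acts isometrically.
By the Cartan decomposition, an element $s$ acts on the normal bundle of the foliation
with singular values $\|s\|^{\pm1}$, each of multiplicity $h$.

Let $Z=Z_0+W$, where $W$ is small, divergence-free and tangent to the foliation. The
Liouville measure is then invariant and ergodic, and $f^t(z)=z\cdot s(z,t)$ for a cocycle
$s$ in $\mathrm{SL}_2(\R)$. The Liouville exponents on the normal bundle are $\pm\omega$,
each $h$ times, where $\omega=\lim t^{-1}\log\|s(z,t)\|$ is the speed at which a typical
orbit escapes in the universal cover. The exponents along the leaves are
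$\lambda,0,-\lambda$, as the sum of all exponents vanishes. Here $\omega$ is close to $1$
and $\lambda$ is close to $2$.

The Liouville measure comes from an ergodic measure $\nu$ on $\Sigma$. An orbit segment of
duration $r^f_n$ stays close to a geodesic segment of length $r_n$, so
$\omega=\int r\,d\nu/\int r^fd\nu$. Pesin's entropy formula and $\Pr(-Qr)=0$ give
\[ h\omega+\lambda=\frac{\ent(\nu)}{\int r^fd\nu}\le Q\omega=h\omega+2\omega. \]
Thus $\omega<\lambda\le2\omega$, and the Liouville exponents are $1/2$-pinched for every
such $W$.

Now fix a periodic orbit $\gamma$ of $g^t$. Choose flow box coordinates $(t,a,b,u)$ in which
$Z_0=\partial_t$, the leaves are the level sets of $u$, and $\gamma$ meets the box in the
$t$-axis. Arrange that $\partial_a$ and $\partial_b$ span the leafwise unstable and stable
directions along $\gamma$, modulo $Z_0$. Let $\varrho$ be the Liouville density, let
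$k\ge0$ be a bump function that is positive somewhere on $\gamma$, and put
\[ W=\epsilon\varrho^{-1}\bigl(\partial_b(abk)\,\partial_a-\partial_a(abk)\,\partial_b\bigr),
 \qquad\epsilon>0. \]
This field is divergence-free, tangent to the leaves and zero on $\gamma$. The normal
exponents of $\gamma$ remain $\pm1$, while its leafwise unstable multiplier is multiplied by
$\exp(\epsilon\int_\gamma k/\varrho)>1$. Hence $\lambda_d^+(\gamma)>2\lambda_1^+(\gamma)$.
These flows converge to $g^t$ in $C^\infty$ as $\epsilon\to0$, and none of them is smoothly
orbit equivalent to $g^t$.
\end{example}

\appendix

\section{Reduction to a one-sided shift}

The following matrix version of Sinai's lemma is the usual reduction by stable
holonomies. We give the proof in order to keep track of the uniformity. Products
$D_n$ over $\Sigma$ are ordered as in Section \ref{sec:cocycles}.

\begin{lemma}\label{lem:onesided}
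cf.\ \cite{BV04}. Let $O:\Sigma\to\mathrm O(h)$ satisfy $\|O\|_\theta\le K$. There are
$\varepsilon,K'>0$ such that, for every $D:\Sigma\to\GL_h(\R)$ with $\|D\|_\theta\le K$ and
$\|D-O\|_\infty\le\varepsilon$, there is a continuous map $U_D:\Sigma\to\GL_h(\R)$ for which
\[ D^+(x)=U_D(x)D(x)U_D(\sigma x)^{-1} \]
depends only on $(x_k)_{k\ge0}$ and satisfies $\|D^+\|_{\theta^{1/4}}\le K'$. The map $U_O$
takes orthogonal values, and $\|D^+-O^+\|_\infty\to0$ as $\|D-O\|_\infty\to0$.
\end{lemma}

\begin{proof}
Choose $\varepsilon$ so that $\Lambda=\max(\|D\|_\infty,\|D^{-1}\|_\infty)$ satisfies
$\Lambda^2\le\theta^{-1/4}$. Fix an admissible past for each symbol, and let $x^*$ be obtained
from $x$ by replacing $(x_k)_{k<0}$ with the past chosen for $x_0$. Put
$U^n(x)=D_n(x^*)D_n(x)^{-1}$. Then
\[ U^{n+1}(x)-U^n(x)=D_n(x^*)\bigl(D(\sigma^nx^*)D(\sigma^nx)^{-1}-I\bigr)D_n(x)^{-1} \]
has norm at most $C\Lambda^{2n}\theta^n\le C\theta^{n/2}$. The same estimate holds for the
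inverses. So $U^n$ converges to an invertible $U_D$, with $\|U_D^{\pm1}\|_\infty\le C$ and
$\|U_D-U^n\|_\infty\le C\theta^{n/2}$ uniformly in $D$. In particular $U_O$ is orthogonal and
$U_D\to U_O$ uniformly as $D\to O$. We have
\[ D^+(x)=\lim_{n\to\infty}D_{n+1}(x^*)\,D_n((\sigma x)^*)^{-1}, \]
which depends only on $(x_k)_{k\ge0}$. Finally, if $x_k=y_k$ for $|k|<2n$, then changing one
factor at a time gives $\|U^n(x)-U^n(y)\|\le Cn\Lambda^{2n}\theta^n\le C\theta^{n/2}$. Hence
$|U_D|_{\theta^{1/4}}\le C$, and the bound for $D^+$ follows.
\end{proof}

\end{document}
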